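\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{A local Malgrange--Ehrenpreis theorem\\ for symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every non-zero invariant differential operator on a symmetric
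space $G/H$ is locally solvable. The Lie group $G$ is arbitrary, and $H$ need
not be compact. On functions of small support the invariant operators satisfy
the same $L^2$-inequalities as the corresponding constant coefficient operators
on the tangent space.%
\footnote{2020 Mathematics Subject Classification: 22E30, 35A01, 43A85, 58J70}
\end{abstract}

\section{Introduction}

By the theorem of Malgrange and Ehrenpreis, every non-zero constant coefficient
operator $P(-i\partial)$ on $\R^n$ has a fundamental solution. H\"ormander
\cite{Ho1} gave the local theory a precise form: the inequality
$\|Q(-i\partial)f\|_2\le C\|P(-i\partial)f\|_2$ holds for test functions in a
bounded open set if and only if $\tilde Q/\tilde P$ is bounded, where
\begin{equation}\label{e:tilde}
\tilde P(\xi)^2=\sum_\alpha|P^{(\alpha)}(\xi)|^2,\qquad
P^{(\alpha)}=\partial^\alpha P .
\end{equation}
Helgason extended the existence of fundamental solutions to Riemannian symmetric
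spaces of the noncompact type in \cite{He1}, and solvability has since been one
of the basic problems for invariant operators on homogeneous spaces (see
\cite{He3}). For a general symmetric space even local solvability has, to our
knowledge, remained open, also when the group is semisimple.

The purpose of this paper is to prove local solvability for all non-zero
invariant operators on all symmetric spaces, together with the analogue of
H\"ormander's criterion. The role of small support is best seen on the circle. There
$P(-i\partial)$ has a kernel as soon as $P$ vanishes at an integer. However, if
$f$ is supported in an arc of length less than $2\pi$, its Fourier coefficients
are values of an entire function, and Parseval's formula holds on every real
translate of $\Z$. A translate which avoids the zeros of $P$ gives
$\|f\|_2\le C\|P(-i\partial)f\|_2$. Thus small support allows us to exchange the
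true spectrum for a Euclidean one. \'Olafsson and Schlichtkrull \cite{OS1} showed
that this remains so on a compact symmetric space $U/K$: invariant kernels of
small support correspond to entire functions of exponential type, and they can be
built from Euclidean data by passing through the group while keeping track of
the support.

The construction in \cite{OS1} ends with an integration over $K$. For noncompact $H$ there is no
such integration, and in general there are no invariant functions of small
support. We also work with small support, but replace invariance by Gevrey regularity
under the action of $G$. We show that a kernel of this kind defines a bounded
operator on $L^2$ when its Euclidean Fourier transform is bounded, in a sense made
precise in Theorem \ref{t:L2}. No Plancherel formula is involved. A Euclidean
parametrix can then be carried over to $G/H$.

Let us review the cases in which solvability was known. On Riemannian symmetric
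spaces of the noncompact type it holds globally \cite{He2}. Criteria for
Riemannian spaces with compact factors are given in \cite{Da} and \cite{OS2}.

If the symmetric space is a Lie group, the operators are the bi-invariant ones.
Local solvability was proved by Ra\"{\i}s \cite{Ra} for nilpotent groups, by
Helgason \cite{He2} for semisimple groups, by Duflo--Ra\"{\i}s \cite{DR} and
Rouvi\`ere \cite{Ro0} for solvable groups, and by Duflo \cite{Du1} in general.
Another proof, based on Kontsevich quantization, is in \cite{ADS}.

If the space is solvable, or `very symmetric' like $G_\C/G_\R$, the problem can
be transferred to the tangent space by the method of Kashiwara and Vergne
\cite{KV}, as developed by Rouvi\`ere \cite{Ro1}, \cite{Ro2} and Torossian
\cite{To}. This is the work closest to ours. It rests on a change of variables,
which exists for all symmetric spaces, and on a trace identity, which does not
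hold in general (see the final remarks of \cite{To}). We need only the change of
variables.

For non-Riemannian semisimple or reductive symmetric spaces there are global
results for particular operators. Chang \cite{Ch} treated the Laplacian, van den
Ban and Schlichtkrull \cite{BS1}, \cite{BS2} treated operators subject to a
regularity condition, and Andersen \cite{An} constructed invariant fundamental
solutions for a class of operators on ${\rm GL}(n,\C)/{\rm U}(p,q)$.

The paper is arranged as follows. Notation is fixed in Section \ref{s:not}, and
the main theorem is stated in Section \ref{s:main}. Rouvi\`ere's change of
variables is recalled, with a proof, in Section \ref{s:Rou}, and it yields a
normal form for the operators in Section \ref{s:D}. The central argument is the
$L^2$-estimate of Sections \ref{s:ker}--\ref{s:L2}. The symbols there are defined
by means of geodesics, as in Widom \cite{Wi}; related boundedness criteria on
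nilpotent groups go back to Howe \cite{How}. The parametrix is constructed in
Section \ref{s:par}, on the model of H\"ormander's treatment of operators of
constant strength (\cite{Ho3}, Ch.~XIII), and the proof is completed in Section
\ref{s:proof}. In Section \ref{s:sphere} the sphere $S^3$ is used to show that
neither `local' nor `symmetric' can be omitted.

\section{Basic notation}\label{s:not}

Let $G$ be a connected real Lie group with an involution $\sigma$, let $H$ be an
open subgroup of the group of $\sigma$-fixed points, and put $M=G/H$, with origin
$o$. Let $\fg=\fh\oplus\fq$ be the eigenspace decomposition, and $n=\dim\fq$. We
write $e^X=\exp X$, and $1$ for the unit of $G$. For $h\in H$, $X\in\fq$ and
$\xi\in\fq^*$ we put $hX=\Ad(h)X$ and $h\xi=\xi\circ\Ad(h)^{-1}$, and we denote by
$\det h$ the determinant of $h$ on $\fq$.

We fix a basis of $\fq$. It provides coordinates, Euclidean norms and Lebesgue
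measures on $\fq$ and $\fq^*$, none of which need be $H$-invariant. The Fourier
transform is $\hat F(\xi)=\int F(X)e^{-i\xi(X)}dX$. Let $B_r\subset\fq$ be the open
ball of radius $r$ about $0$, and put $G_r=\exp(B_r)H$, $M_r=G_r/H$. We fix
$r_0>0$ such that $(X,h)\mapsto e^Xh$ is an analytic diffeomorphism of
$B_{r_0}\times H$ onto the open set $G_{r_0}$.

Let $\chi\colon H\to\C^\times$ be a continuous character. The space
$C^\infty(M,\chi)$ of smooth sections of the associated line bundle consists of
the $f\in C^\infty(G)$ with $f(gh)=\chi(h)f(g)$. Functions on $M$ correspond to
$\chi=1$, and densities to $\chi=|\det|$. For $f$ with compact support in
$M_{r_0}$ we put
$$\|f\|^2=\int_{B_{r_0}}|f(e^X)|^2\,dX.$$
Let $\chi'=\chi^{-1}|\det|$. Sections for $\chi$ and $\chi'$ have the invariant
pairing $\langle f,f'\rangle=\int_Mff'$, and distribution sections for $\chi$ are
the continuous linear forms on $C_c^\infty(M,\chi')$. On $M_{r_0}$ the pairing is
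$\int f(e^X)f'(e^X)J_M(X)\,dX$, with $J_M$ smooth and positive. The
half-densities, for which the character is $\chi_0=|\det|^{1/2}$, carry the
invariant inner product $(f,f')=\langle f,\overline{f'}\rangle$. Its norm is
equivalent to $\|\cdot\|$ on $M_r$ for $r<r_0$.

Let $L_1,L_2,\dots$ be a basis for the right invariant vector fields on $G$. They
act on $C^\infty(M,\chi)$, they commute with the invariant differential
operators, and they are skew-symmetric on half-densities. Let $V_1,V_2,\dots$ be
the linear vector fields $X\mapsto[T,X]$ on $\fq$, where $T$ runs through a basis
of $\fh$. For a finite sequence $I$ of indices, of length $|I|\ge0$, we denote by
$L^I$ and $V^I$ the corresponding ordered products. The letter $C$ denotes
constants, which may change from line to line.

\section{Main theorem}\label{s:main}

Let $\cI_m$ be the space of $H$-invariant complex polynomials on $\fq^*$ of degree
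at most $m$. For $P\in\cI_m$ and $f\in C^\infty(M,\chi)$ put
$$D_Pf(g)=P(-i\partial_X)f(ge^X)\big|_{X=0}.$$
The map $P\mapsto D_P$ is a linear bijection of $\cI_m$ onto the space of
$G$-invariant differential operators of order at most $m$ on $C^\infty(M,\chi)$.
Indeed, if $D$ is such an operator, then $Df(1)=P(-i\partial_X)f(e^X)|_{X=0}$ for
a unique polynomial $P$. Invariance of $D$ gives the formula at every $g$, and
$Df(h)=\chi(h)Df(1)$ shows that $P$ is $H$-invariant.

Define $\tilde P$ by (\ref{e:tilde}). If $P\ne0$, some derivative of $P$ is a
non-zero constant, and hence $\inf\tilde P>0$.

\begin{thm}[The local Malgrange--Ehrenpreis theorem]\label{t:main}
Let $M=G/H$ be a symmetric space, $\chi$ a character of $H$, and $m\ge0$. There
exist an open neighborhood $U$ of $o$ and a constant $C$ with the following
properties for every non-zero $P\in\cI_m$.

\smallskip
{\rm (i)} For all $f\in C_c^\infty(U,\chi)$ we have
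$(\inf\tilde P)\,\|f\|\le C\|D_Pf\|$.

{\rm (ii)} For every distribution section $f$ on $M$ there is a distribution
section $u$ with $D_Pu=f$ on $U$. If $f$ is smooth, or locally square integrable,
then $u$ can be chosen with the same property.

{\rm (iii)} Let $Q\in\cI_m$, and assume that $D_Q$ commutes with $D_P$. An
inequality $\|D_Qf\|\le C'\|D_Pf\|$ holds on $C_c^\infty(U,\chi)$ if and only if
$\tilde Q/\tilde P$ is bounded. In that case one can take
$C'=C\sup\tilde Q/\tilde P$.

\smallskip
In particular, every non-zero invariant differential operator on $M$ has a local
fundamental solution, and is locally solvable at every point.
\end{thm}

\begin{rem}
For operators on functions, or on any real power of the density bundle, the
assumption of commutativity in (iii) is always satisfied (Lichnerowicz \cite{Li},
Duflo \cite{Du2}, Cattaneo--Torossian \cite{CT}). This fact is not used below.
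The neighborhood which we obtain depends on $m$. We do not show that it can be
chosen independently of $m$, nor that the fundamental solution can be chosen
$H$-invariant when $H$ is noncompact.
\end{rem}

\section{The lemma of Rouvi\`ere}\label{s:Rou}

The following result is due to Rouvi\`ere (see \cite{Ro1}, \cite{Ro2}). It says
that the sides of a small geodesic triangle in $M$ are congruent to the sides
$X$, $Y$, $X+Y$ of a triangle in $\fq$.

\begin{lemma}\label{l:Rou}
There exist $0<r_1<r_0/2$ and analytic maps $a,b,k$ from a neighborhood of
$\bar B_{r_1}\times\bar B_{r_1}$ into $H$, such that $a(X,0)=1$,
\begin{equation}\label{e:Rou}
e^{a(X,Y)X}\,e^{b(X,Y)Y}=e^{X+Y}\,k(X,Y),
\end{equation}
and such that $\Phi(X,Y)=(aX,bY)$ is a diffeomorphism onto a neighborhood of
$(0,0)$.
\end{lemma}

\begin{proof}
All maps below are analytic near the origin. Define $Z=Z(X,Y)\in\fq$ by
$e^Xe^Y\in e^ZH$. Applying $g\mapsto g\sigma(g)^{-1}$ we find
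$e^{2Z}=e^Xe^{2Y}e^X$, and hence $2e^{\ad X}Y=\log(e^{2Z}e^{-2X})$. The
Campbell--Hausdorff formula reads
$$\log(e^Se^T)=S+\int_0^1\psi(e^{\ad S}e^{\tau\ad T})T\,d\tau,\qquad
\psi(w)=\frac{w\log w}{w-1}.$$
Since $\psi(w)-1$ is divisible by $w-1$, it gives
$\log(e^Se^T)=S+T+[S,F_1]+[T,F_2]$, with $\fg$-valued maps $F_i(S,T)$ which vanish
at the origin. Therefore
$$W:=X+e^{\ad X}Y-Z=[Z,F_1]-[X,F_2].$$
Only the $\fh$-components of $F_1,F_2$ contribute to the $\fq$-component of $W$.
As $\sinh(\ad X)/\ad X$ is invertible and preserves $\fh$, and likewise for $Z$,
this component can be written $\sinh(\ad X)T_1+\sinh(\ad Z)T_2$ with
$T_i(X,Y)\in\fh$ and $T_i(0,0)=0$. The maps
$$A=W-e^{\ad X}T_1-e^{\ad Z}T_2,\qquad A'=A+T_1$$
thus have values in $\fh$ and vanish at the origin.

Put $z=e^Xe^Yo=e^Zo$, and write $S\cdot z$ for the tangent vector at $z$ generated
by $S\in\fg$. The derivative of $e^Xe^Yo$ in the direction $([A,X],[A',Y])$ is
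$$\big(A+e^{\ad X}(A'-A)\big)\cdot z=W\cdot z,$$
because $e^{\ad Z}\fh$ fixes $z$. Its derivative in the direction $(X,Y)$ is
$(X+e^{\ad X}Y)\cdot z$, and the derivative of $e^Zo$ in the direction $Z$ is
$Z\cdot z$. Hence the differential $dZ$ at $(X,Y)$ satisfies
$$dZ(X,Y)-Z=dZ([A,X],[A',Y]).$$
Put $Z_t(X,Y)=t^{-1}Z(tX,tY)$, and define $A_t$, $A_t'$ in the same way. These maps
are analytic also at $t=0$, we have $Z_0=X+Y$, and the last identity becomes
$\partial_tZ_t=dZ_t([A_t,X],[A'_t,Y])$. Now solve
$$\dot a_ta_t^{-1}=-A_t(a_tX,b_tY),\qquad
\dot b_tb_t^{-1}=-A'_t(a_tX,b_tY),\qquad a_0=b_0=1$$
in $H\times H$. For $X=Y=0$ the solution is constant, so for small $X,Y$ it exists
on $[0,1]$ and is analytic in $(X,Y)$. By construction $Z_t(a_tX,b_tY)$ is
independent of $t$. This gives (\ref{e:Rou}) with $a=a_1$, $b=b_1$, and the
differential of $\Phi$ at the origin is the identity. Finally (\ref{e:Rou})
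implies $a(X,0)X=X$, so we may replace $a(X,Y)$ by $a(X,Y)a(X,0)^{-1}$.
\end{proof}

\section{The invariant differential operators}\label{s:D}

In exponential coordinates $D_P$ differs from $P(-i\partial)$ by terms which
involve only proper derivatives of $P$ and vector fields tangent to the
$H$-orbits. To see this we use Kuranishi's substitution from the theory of
pseudodifferential operators.

\begin{lemma}\label{l:Kur}
Let $\gamma$ be a smooth map from a neighborhood of $0\in\fq$ into $H$, and put
$\Gamma(Y)=\gamma(Y)Y$ and $J_\gamma=|\det d\Gamma|/|\det\gamma|$. For
$P\in\cI_m$ and $u$ smooth near $0$,
$$P(-i\partial)u(0)=P(-i\partial)(J_\gamma\cdot u\circ\Gamma)(0).$$
\end{lemma}

\begin{proof}
The map $\Gamma$ is a local diffeomorphism at $0$, and we may assume that $u$ has
small support. Let $\phi\in C_c^\infty(\fq^*)$ with $\phi(0)=1$. The left side is
the limit for $\epsilon\to0$ of
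$(2\pi)^{-n}\iint P(\eta)\phi(\epsilon\eta)e^{-i\eta(Y)}u(Y)\,dY d\eta$. We replace
$(Y,\eta)$ by $(\gamma(Y)Y,\gamma(Y)\eta)$. This changes neither $P(\eta)$ nor
$\eta(Y)$, and we obtain
$$(2\pi)^{-n}\int P(\eta)\int e^{-i\eta(Y)}\phi(\epsilon\gamma(Y)\eta)\,
J_\gamma(Y)\,u(\Gamma(Y))\,dY\,d\eta .$$
The $Y$-derivatives of $\phi(\epsilon\gamma(Y)\eta)$ are bounded uniformly in
$\epsilon$ and $\eta$. Hence the inner integral decreases rapidly in $\eta$,
uniformly in $\epsilon$, and dominated convergence applies.
\end{proof}

\begin{prop}\label{p:normal}
There exist functions $c_{\alpha,I}\in C^\infty(B_{r_1})$ such that for all
$P\in\cI_m$ and $f\in C^\infty(M,\chi)$, with $F=f\circ\exp$, we have on $B_{r_1}$
\begin{equation}\label{e:normal}
(D_Pf)\circ\exp=P(-i\partial)F+\sum_{0<|\alpha|\le m}\ \sum_{|I|\le m}
P^{(\alpha)}(-i\partial)\,V^I(c_{\alpha,I}F).
\end{equation}
\end{prop}

\begin{proof}
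Fix $X\in B_{r_1}$ and put $\gamma=a^{-1}b$. Conjugating (\ref{e:Rou}) by $a^{-1}$ we
find $f(e^Xe^{\gamma Y})=\chi(k)F(a^{-1}(X+Y))$. By Lemma \ref{l:Kur},
$$D_Pf(e^X)=P(-i\partial_Y)\big[J(X,Y)F(a(X,Y)^{-1}(X+Y))\big]_{Y=0},$$
where $J$ is smooth near $B_{r_1}\times\{0\}$ and independent of $P$ and $f$. The
case $P=1$ shows that $J(X,0)=1$. The function in brackets is $v(Y,Y)$, where
$v(Y',Y)=J(X,Y')F(a(X,Y')^{-1}(X+Y))$. By Taylor's formula for $P$,
$$D_Pf(e^X)=\sum_\alpha\frac1{\alpha!}\,
P^{(\alpha)}(-i\partial_Y)(-i\partial_{Y'})^\alpha v(0,0).$$
Since $a(X,0)=1$, we have $v(0,Y)=F(X+Y)$, and $\partial_{Y'}^\alpha v(0,Y)$ is a
linear combination of the $(V^IF)(X+Y)$ with $|I|\le|\alpha|$, whose coefficients
are smooth functions of $X$. This proves (\ref{e:normal}), except that the
coefficients stand to the left of $P^{(\alpha)}(-i\partial)V^I$. They are moved to
the right by means of the operator identities
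$$c\circ P^{(\alpha)}(-i\partial)=\sum_\nu\frac1{\nu!}
P^{(\alpha+\nu)}(-i\partial)\circ\big((i\partial)^\nu c\big),\qquad
c\circ V_j=V_j\circ c-(V_jc).\qedhere$$
\end{proof}

\section{Kernels of small support}\label{s:ker}

For small $x,y\in\fq$ define $\ell(x,y)\in B_{r_0}$ and $h(x,y)\in H$ by
$$e^{-x}e^y=e^{\ell(x,y)}h(x,y).$$
We fix $0<r<r_1/2$ so small that, for all $x,y,z\in B_{2r}$, these are defined and
\begin{equation}\label{e:r}
\ell(x,y)\in B_{r_1/2},\qquad
\big(\ell(x,y),\,h(x,y)\ell(y,z)\big)\in\Phi(B_{r_1/2}\times B_{r_1/2}).
\end{equation}
The map $(x,y)\mapsto(x,\ell(x,y))$ is a diffeomorphism of $B_{2r}\times B_{2r}$
onto a neighborhood of $(0,0)$.

Let $f\in C_c^\infty(M_r,\chi)$ and $x\in B_{2r}$. We put $f_x(X)=f(e^xe^X)$ for
$X\in B_{r_0}$, and $f_x=0$ elsewhere. Then $f_x\in C_c^\infty(B_{r_1/2})$, and under
the substitution $X=\ell(x,y)$,
\begin{equation}\label{e:w}
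f_x(X)\,dX=w_\chi(x,y)f(e^y)\,dy,\qquad
w_\chi=\chi(h)^{-1}|\det\partial_y\ell|.
\end{equation}

\begin{defi}
A \emph{symbol} is a smooth function $s$ on $G_r\times\fq^*$ with
$s(gh,\xi)=s(g,h\xi)$ for $h\in H$. For $j\ge0$ and $\theta\ge1$ we put
$$|s|_j=\max_{|I|\le j}\ \sup_{g,\xi}|L^Is(g,\xi)|,\qquad
\|s\|_\theta=\sup_j\frac{|s|_j}{\theta^j\,j!^2}.$$
\end{defi}

Each $L^Is$ is again a symbol, so it suffices to take the supremum over $g=e^x$,
$x\in B_r$. Leibniz' rule and the inequality
\begin{equation}\label{e:binom}
\sum_{i=0}^j\binom ji\,i!^2\,(j-i)!^2\le2^jj!^2
\end{equation}
give $\|s_1s_2\|_{2\theta}\le\|s_1\|_\theta\|s_2\|_\theta$.

In the rest of this section we work with half-densities. Let $\cK$ be the space
of operators $K\colon C^\infty(M,\chi_0)\to C_c^\infty(M_r,\chi_0)$ of the form
$$Kf(e^x)=\int K(x,y)f(e^y)\,dy,\qquad K(\cdot,\cdot)\in C_c^\infty(B_r\times B_r).$$
It is an algebra, closed under adjoints with respect to $(\cdot,\cdot)$. By
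(\ref{e:w}) we can write
$$Kf(g)=\int_\fq\kappa(g,X)f(ge^X)\,dX,\qquad g\in G.$$
Here the \emph{kernel} $\kappa\in C^\infty(G\times\fq)$ is determined by
\begin{equation}\label{e:kappa}
\kappa(e^x,\ell(x,y))\,w_{\chi_0}(x,y)=K(x,y),\qquad
\kappa(gh,X)=|\det h|\,\kappa(g,hX),
\end{equation}
for $x,y\in B_r$ and $h\in H$, and it is zero at all remaining points. The
\emph{symbol of} $K$ is
$$s_K(g,\xi)=\int_\fq\kappa(g,X)e^{i\xi(X)}\,dX.$$
For each $g$ it is a Euclidean Paley--Wiener function, and it takes the place of
the holomorphic extension of the Fourier coefficients in \cite{OS1}. We write
$|K|_j=|s_K|_j$ and $\|K\|_\theta=\|s_K\|_\theta$.

Composition in $\cK$ does not correspond to multiplication of symbols, but the
following estimate is a sufficient substitute. Put $N=2n+1$.

\begin{lemma}\label{l:prod}
There is a constant $C$ such that for all $K,K_1,K_2\in\cK$,
$$|K_1K_2|_0\le C|K_1|_N|K_2|_N,\qquad |K^*|_0\le C|K|_N .$$
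\end{lemma}

\begin{proof}
We begin with a Euclidean remark. Let $v\in C_c^\infty(\R^d\times\R^d)$ vanish when
the first variable is outside a fixed ball, and put
$S(W',\zeta)=\int v(W',W)e^{i\zeta\cdot W}dW$. If $\hat S$ is the Fourier transform
of $S$ in the first variable, then by Fourier inversion
\begin{equation}\label{e:freeze}
\Big|\int v(W,W)e^{i\zeta\cdot W}dW\Big|
=(2\pi)^{-d}\Big|\int\hat S(\tau,\zeta+\tau)\,d\tau\Big|
\le C\max_{|\nu|\le d+1}\sup|\partial_{W'}^\nu S| .
\end{equation}

Let $g=e^x$ with $x\in B_r$, and let $\xi\in\fq^*$. Choose
$f\in C^\infty(M,\chi_0)$ with $f(ge^X)=e^{i\xi(X)}$ for $X\in B_{2r_1}$. Then
$$s_{K_1K_2}(g,\xi)=K_1K_2f(g)
=\iint\kappa_1(g,X)\kappa_2(ge^X,Y)f(ge^Xe^Y)\,dY\,dX.$$
Where the integrand is non-zero, we have $X=\ell(x,y)$ for some $y\in B_r$. Then
$ge^X=e^yh(x,y)^{-1}$, and hence $Y=h(x,y)\ell(y,z)$ for some $z\in B_r$. By
(\ref{e:r}) we can therefore substitute $\Phi(X,Y)$ for $(X,Y)$, and insert a
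cutoff function which is $1$ on $B_{r_1/2}\times B_{r_1/2}$. Using (\ref{e:Rou}) and
(\ref{e:kappa}), and writing $b'=e^{aX}b$, we obtain
$$s_{K_1K_2}(g,\xi)=\iint J(X,Y)\,\kappa_1(ga(X,Y),X)\,\kappa_2(gb'(X,Y),Y)\,
e^{i\xi(X+Y)}\,dX\,dY.$$
Here $J\in C_c^\infty(B_{r_1}\times B_{r_1})$ is the product of the cutoff function
and $\chi_0(k)|\det d\Phi|\,|\det a\det b|^{-1}$. We apply (\ref{e:freeze}) with
$W=(X,Y)$, $\zeta=(\xi,\xi)$ and
$$v(W',W)=J(W')\,\kappa_1(ga(W'),X)\,\kappa_2(gb'(W'),Y).$$
For this function
$S(W',(\eta_1,\eta_2))=J(W')\,s_{K_1}(ga(W'),\eta_1)\,s_{K_2}(gb'(W'),\eta_2)$. The
points $ga(W')$ and $gb'(W')$ stay in a fixed compact subset of $G$, and the $L_i$
form a frame on $G$. Hence the $W'$-derivatives of $S$ of order at most $N$ are
bounded by $C|K_1|_N|K_2|_N$. This proves the first inequality.

For the second we have $K^*(x,y)=\overline{K(y,x)}J_M(y)/J_M(x)$. If $X=\ell(x,y)$
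and $h=h(x,y)$, then $\ell(y,x)=-h^{-1}X$ and $e^y=e^xe^Xh$, so that
$\kappa(e^y,\ell(y,x))=|\det h|\,\kappa(e^xe^X,-X)$. After insertion of a cutoff
function of $(x,y)$ which is $1$ on $B_r\times B_r$, the kernel of $K^*$ is thus
$$\kappa^*(e^x,X)=J^*(x,X)\,\overline{\kappa(e^xe^X,-X)},\qquad x\in B_r,$$
with a fixed $J^*\in C_c^\infty(B_{2r}\times B_{r_1})$. Now (\ref{e:freeze}) applies
with $d=n$ and $S(X',\xi)=J^*(x,X')\,\overline{s_K(e^xe^{X'},\xi)}$.
\end{proof}

Each multiplication costs $N$ derivatives. We shall estimate the operator norm
through high powers of $K^*K$, as in the proof of the Cotlar--Stein lemma. If the
powers are formed by repeated squaring, the loss is absorbed in the same way as
in a Nash--Moser iteration.

\begin{prop}\label{p:bdd}
For each $\theta\ge1$ there is a constant $C_\theta$ such that
$\|Kf\|\le C_\theta\|K\|_\theta\|f\|$ for all $K\in\cK$ and
$f\in C_c^\infty(M_r,\chi_0)$.
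\end{prop}

\begin{proof}
Since $L_i$ is right invariant, $[L_i,K]$ has the kernel $L_i\kappa$ and the symbol
$L_is_K$. The map $K\mapsto[L_i,K]$ is a derivation of $\cK$, and it commutes with
the adjoint because $L_i$ is skew-symmetric. Hence Lemma \ref{l:prod} gives
$$|K_1K_2|_j\le C\sum_{i=0}^j\binom ji|K_1|_{i+N}|K_2|_{j-i+N},\qquad
|K^*|_j\le C|K|_{j+N}.$$
From $(i+N)!\le2^{i+N}i!\,N!$ we get
$|K|_{i+N}\le C\theta^N(4\theta)^i\,i!^2\,\|K\|_\theta$. By (\ref{e:binom}) there is
therefore a constant $C_1\ge1$ such that, for all $\theta\ge1$,
\begin{equation}\label{e:tame}
\|K_1K_2\|_{8\theta}\le C_1\theta^{2N}\|K_1\|_\theta\|K_2\|_\theta,\qquad
\|K^*\|_{4\theta}\le C_1\theta^N\|K\|_\theta .
\end{equation}

Assume $\|K\|_\theta<\infty$, and put
$$T_j=(K^*K)^{2^j}\in\cK,\qquad\theta_j=32\cdot8^j\theta,\qquad
u_j=C_1(8\theta_j)^{2N}\|T_j\|_{\theta_j}.$$
By (\ref{e:tame}) we have $u_0\le C_\theta\|K\|_\theta^2$, and
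$$u_{j+1}\le C_1^2(64\theta_j^2)^{2N}\|T_j\|_{\theta_j}^2=u_j^2 .$$
Thus $|T_j|_0\le u_j\le u_0^{2^j}$.

Let $f\in C_c^\infty(M_r,\chi_0)$ with $(f,f)=1$. We have
$$T_jf(e^x)=(2\pi)^{-n}\int s_{T_j}(e^x,\xi)\hat f_x(\xi)\,d\xi,$$
and the $L^1$-norm of $\hat f_x$ is bounded for $x\in B_r$. Hence
$(T_jf,f)\le C_f|T_j|_0$, with $C_f$ independent of $j$. The Cauchy--Schwarz
inequality gives $(T_jf,f)^2\le(T_{j+1}f,f)$, and so
$$(Kf,Kf)=(T_0f,f)\le(T_jf,f)^{2^{-j}}\le C_f^{2^{-j}}u_0 .$$
Now let $j\to\infty$.
\end{proof}

\section{The $L^2$-estimate}\label{s:L2}

We next pass to symbols which are not of Paley--Wiener type. For a bounded symbol
$s$ and for $c\in C^\infty(B_r\times B_r)$, $F\in C_c^\infty(B_r)$, put
$$\Op(s,c)F(x)=(2\pi)^{-n}\int s(e^x,\xi)
\Big(\int e^{-i\xi(\ell(x,y))}c(x,y)F(y)\,dy\Big)d\xi,\qquad x\in B_r.$$
The inner integral decreases rapidly in $\xi$. For $2\delta<r$ let
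$$[c]_\delta=\max_{|\nu|\le N}\ \delta^{|\nu|}
\sup_{B_{2\delta}\times B_{2\delta}}|\partial^\nu c|.$$
As $\delta\to0$, this is $O(1)$, and it is $O(\delta)$ if $c(0,0)=0$.

\begin{thm}\label{t:L2}
There exist $0<\delta_0<r/2$, and for each $\theta\ge1$ a constant $C_\theta$, such
that
$$\|\Op(s,c)F\|_{L^2(B_\delta)}\le C_\theta\,\|s\|_\theta\,[c]_\delta\,\|F\|_{L^2}$$
for all $s$ and $c$, all $\delta\le\delta_0$, and all $F\in C_c^\infty(B_\delta)$.
\end{thm}

For the proof we need a supply of symbols. The following estimate is standard.
Let $\beta(\tau)=e^{-1/\tau}$ for $\tau>0$, and $\beta(\tau)=0$ otherwise.

\begin{lemma}\label{l:Gev}
Let $\tilde L_1,\dots,\tilde L_p$ be analytic vector fields on an open set
$\Omega\subset\R^d$. Let $v$ be analytic on $\Omega$, or let $v=\beta\circ\phi$ with
$\phi$ real-valued and analytic. Then on each compact subset of $\Omega$ we have
$|\tilde L^Iv|\le C^{|I|+1}|I|!^2$ for all $I$.
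\end{lemma}

\begin{proof}
Extend the analytic data to a complex neighborhood of the compact set, and let $z$
be a point of the set. Suppose $v$ extends holomorphically, with bound $A$, to the
complex ball about $z$ of small radius $\epsilon$. Applying Cauchy's inequality
$j=|I|$ times, and reducing the radius by $\epsilon/j$ each time, we get
$|\tilde L^Iv(z)|\le A(Cj/\epsilon)^j\le A(Ce/\epsilon)^jj!$. This settles the first
case. In the second, all derivatives vanish at $z$ unless $\tau=\phi(z)>0$. Then we
take for $\epsilon$ a fixed small multiple of $\tau$, so that $|\phi-\tau|\le\tau/2$
on the ball. We can take $A=e^{-2/(3\tau)}$, and
$\tau^{-j}e^{-2/(3\tau)}\le(3/2)^jj!$.
\end{proof}

Let $\mathcal V$ be an invariant open subset of a finite dimensional real
representation of $H$. For a smooth function $v$ on $B_{r_0}\times\mathcal V$ put
$$v^\sharp(e^xh,\zeta)=v(x,h\zeta),\qquad x\in B_{r_0},\ h\in H,\ \zeta\in\mathcal V.$$
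If $L_i$ is generated by $S\in\fg$, and $e^{\tau S}e^x=e^{x_\tau}h_\tau$, then
\begin{equation}\label{e:sharp}
L_iv^\sharp=(\tilde L_iv)^\sharp,\qquad\text{where}\quad
\tilde L_iv(x,\zeta)=\tfrac d{d\tau}v(x_\tau,h_\tau\zeta)\big|_{\tau=0}.
\end{equation}
The $\tilde L_i$ are analytic vector fields on $B_{r_0}\times\mathcal V$, so Lemma
\ref{l:Gev} applies to them.

\begin{proof}[Proof of Theorem \ref{t:L2}]
Choose $\rho>0$ so that the ball $|x|^2+|X|^2\le\rho^2$ lies in the image of
$B_r\times B_r$ under $(x,y)\mapsto(x,\ell(x,y))$. Put
$v(x,\zeta)=\beta(\rho^2-|x|^2-|\zeta|^2)$, both for $\zeta\in\fq$ and for
$\zeta\in\fq^*$. For $\epsilon>0$ let
$$s_\epsilon(g,\xi)=s(g,\xi)\,v^\sharp(g,\epsilon\xi),\qquad
\kappa_\epsilon(g,X)=v^\sharp(g,X)\,(2\pi)^{-n}\int s_\epsilon(g,\xi)e^{-i\xi(X)}d\xi.$$
Then $\kappa_\epsilon$ is the kernel of an operator $K_\epsilon\in\cK$.

By (\ref{e:sharp}) and Lemma \ref{l:Gev} we have
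$\|s_\epsilon\|_{\theta'}\le C\|s\|_\theta$, where $\theta'$ and $C$ depend only on
$\theta$. The symbol of $K_\epsilon$ is
$$(2\pi)^{-n}\int\big(v^\sharp(g,\cdot)\big)^\wedge(\eta)\,
s_\epsilon(g,\xi+\eta)\,d\eta.$$
For $|I|=j$, the $L^1$-norm of the Fourier transform of $L^Iv^\sharp(e^x,\cdot)$ is
at most
$$C\max_{|\nu|\le n+1}\sup|\partial_X^\nu\tilde L^Iv|
\le C^{j+1}(j+n+1)!^2\le(C')^{j+1}j!^2,$$
by Lemma \ref{l:Gev} with the $\partial/\partial X_i$ added to the vector fields.
Leibniz' rule and (\ref{e:binom}) now give
$\|K_\epsilon\|_{\theta''}\le C\|s\|_\theta$, where $\theta''$ and $C$ depend only on
$\theta$. By Proposition \ref{p:bdd} the operator norm of $K_\epsilon$ is at most
$C_\theta\|s\|_\theta$, uniformly in $\epsilon$.

If $f(e^y)=F(y)$, then $K_\epsilon f(e^x)\to\Op(s,c_0)F(x)$ for $\epsilon\to0$, where
$$c_0(x,y)=v(x,0)\,v(x,\ell(x,y))\,w_{\chi_0}(x,y).$$
By Fatou's lemma, $\Op(s,c_0)$ has norm at most $C_\theta\|s\|_\theta$ for the
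$L^2$-norm on $B_r$.

Choose $\delta_0<r/2$ so that $c_0$ has no zero on
$\bar B_{2\delta_0}\times\bar B_{2\delta_0}$. Let $\omega\in C_c^\infty(B_2)$ be $1$ on
$B_1$, and put $c_1(x,y)=\omega(x/\delta)\omega(y/\delta)c(x,y)/c_0(x,y)$. The
$L^1$-norm of the Fourier transform is unchanged when a function is dilated, and
hence $\|\hat c_1\|_{L^1}\le C[c]_\delta$. For $F\in C_c^\infty(B_\delta)$ and
$x\in B_\delta$,
$$\Op(s,c)F(x)=(2\pi)^{-2n}\iint\hat c_1(\eta,\eta')\,e^{i\eta(x)}
\Op(s,c_0)(e^{i\eta'}F)(x)\,d\eta\,d\eta',$$
and the theorem follows from Minkowski's inequality.
\end{proof}

\section{Construction of a parametrix}\label{s:par}

Fix $0\ne P\in\cI_m$ and a parameter $t\ge1$. We need a substitute for $1/P$ which
is regular under the action of $H$. Following H\"ormander (\cite{Ho3}, Sections 7.3
and 10.2), we take it to be a homogeneous function of the Taylor coefficients of
$P$.

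Let $\cP$ be the space of all complex polynomials on $\fq^*$ of degree at most $m$,
with the action $(hp)(\zeta)=p(h^{-1}\zeta)$. For $p\in\cP$ put
$p_\alpha=\partial^\alpha p(0)$ and $|p|^2=\sum|p_\alpha|^2$. For $Q\in\cI_m$ and
$\xi\in\fq^*$ define $Q_\xi\in\cP$ by $Q_\xi(\zeta)=Q(\xi+t\zeta)$. Then
$$Q_{h\xi}=hQ_\xi,\qquad(Q_\xi)_\alpha=t^{|\alpha|}Q^{(\alpha)}(\xi),$$
and consequently
\begin{equation}\label{e:mu}
\mu(Q):=\sup_\xi|Q_\xi|/|P_\xi|\le t^m\sup\tilde Q/\tilde P,\qquad\mu(P)=1.
\end{equation}

Let $\cR$ be the space of real analytic functions
$R\colon\cP\times(\cP\setminus\{0\})\to\C$ for which $R(q,p)$ is linear in $q$ and
positively homogeneous of degree $-1$ in $p$. We put $R_Q(\xi)=R(Q_\xi,P_\xi)$, and
we identify $R_Q$ with the symbol $(e^xh,\xi)\mapsto R_Q(h\xi)$.

\begin{lemma}\label{l:R}
For each $R\in\cR$ there exist $\theta$ and $C$, independent of $P$, $Q$ and $t$,
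such that $\|R_Q\|_\theta\le C\mu(Q)$.
\end{lemma}

\begin{proof}
Regard $R$ as a function on $B_{r_0}\times\cP\times(\cP\setminus\{0\})$ which is
independent of the first variable. The symbol is $R^\sharp(g,(Q_\xi,P_\xi))$, and by
(\ref{e:sharp}) its derivative by $L^I$ at $(e^x,\xi)$ is
$(\tilde L^IR)(x,Q_\xi,P_\xi)$. The $\tilde L_i$ commute with dilations of $q$ and of
$p$. Hence Lemma \ref{l:Gev}, applied on the set where $|x|\le r$ and $|q|=|p|=1$,
gives $|\tilde L^IR(x,q,p)|\le C^{|I|+1}|I|!^2\,|q|/|p|$.
\end{proof}

Let $\Lambda_1,\dots,\Lambda_n$ be the commuting linear vector fields on
$\cP\times\cP$ which generate simultaneous translation of $q$ and $p$ along the
coordinate axes of $\fq^*$. They preserve $\cR$, and
$$\Lambda^\alpha q_0=q_\alpha,\qquad(\Lambda_jR)_Q=t\,\partial_{\xi_j}R_Q .$$
Put
$$\varphi(p)=\sum_{|\alpha|\le m}(-\Lambda)^\alpha\big(\bar p_\alpha/|p|^2\big),\qquad
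S(\xi)=\varphi(P_\xi).$$
By repeated use of
$(\Lambda_jq_\nu)\psi=\Lambda_j(q_\nu\psi)-q_\nu\Lambda_j\psi$ we find
$R^1,\dots,R^n\in\cR$ such that
$$\sum_\alpha q_\alpha\bar p_\alpha/|p|^2=q_0\,\varphi(p)+\sum_j\Lambda_jR^j(q,p).$$
At $q=p=P_\xi$ the left side is $1$, and therefore
\begin{equation}\label{e:flat}
PS=1-t\sum_j\partial_{\xi_j}R^j_P .
\end{equation}

For $\delta\le\delta_0$ and $f\in C_c^\infty(M_\delta,\chi)$ we define a section $Ef$,
which vanishes outside $M_\delta$, by
$$Ef(e^x)=(2\pi)^{-n}\int S(\xi)\hat f_x(\xi)\,d\xi,\qquad x\in B_\delta.$$

\begin{prop}\label{p:par}
There is a constant $C_2$, independent of $P$, $t$ and $\delta$, such that for all
$f\in C_c^\infty(M_\delta,\chi)$ and all $Q\in\cI_m$ with $\mu(Q)<\infty$,
\begin{align}
\|ED_Qf\|&\le C_2\,\mu(Q)\,\|f\|,\label{e:A}\\
\|ED_Pf-f\|&\le C_2\,(t\delta+t^{-1})\,\|f\|.\label{e:B}
\end{align}
\end{prop}

\begin{proof}
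Since $D_Q$ is invariant, $(D_Qf)_x$ is given by (\ref{e:normal}), with $Q$ and
$f_x$ in place of $P$ and $F$. Hence
$$(2\pi)^nED_Qf(e^x)=\int QS\,\hat f_x\,d\xi
+\sum_{\alpha\ne0,\,I}\int Q^{(\alpha)}S\,
\big(V^I(c_{\alpha,I}f_x)\big)^\wedge d\xi .$$
Here $Q^{(\alpha)}S=t^{-|\alpha|}(q_\alpha\varphi)_Q$, and $q_\alpha\varphi\in\cR$. For
$R\in\cR$, $v\in C_c^\infty(\fq)$ and $h\in H$ a change of variables gives
$$\int R_Q\,(v\circ\Ad h)^\wedge\,d\xi=\int R_Q(h^{-1}\xi)\,\hat v(\xi)\,d\xi
=\int R(h^{-1}Q_\xi,h^{-1}P_\xi)\,\hat v(\xi)\,d\xi .$$
Differentiation at $h=1$ shows that
$\int R_Q\,(V_jv)^\wedge d\xi=\int R'_Q\,\hat v\,d\xi$, where $R'\in\cR$ depends only
on $R$ and $j$. We remove the $V^I$ in this way and apply (\ref{e:w}). With
$F(y)=f(e^y)$ we obtain, on $B_\delta$,
\begin{equation}\label{e:ED}
(ED_Qf)\circ\exp=\Op(QS,w_\chi)F+\sum_{\alpha\ne0,\,I}t^{-|\alpha|}
\Op\big(R^{\alpha,I}_Q,\ w_\chi\cdot c_{\alpha,I}\circ\ell\big)F,
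\end{equation}
where the finitely many $R^{\alpha,I}\in\cR$ are independent of $P$, $Q$ and $t$.
As $QS=(q_0\varphi)_Q$, the estimate (\ref{e:A}) follows from Lemma \ref{l:R} and
Theorem \ref{t:L2}.

Now let $Q=P$. The same results bound the norm of the sum in (\ref{e:ED}) by
$Ct^{-1}\|f\|$. By (\ref{e:flat}), Fourier inversion and an integration by parts
in $\xi$, the first term is
$$F-t\sum_j\Op(R^j_P,\ i\ell_jw_\chi)F,$$
where $\ell_j$ is the $j$-th coordinate of $\ell$. Since $\ell(0,0)=0$ we have
$[\ell_jw_\chi]_\delta\le C\delta$, and (\ref{e:B}) follows.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

We choose first $t$, and then $\delta$, such that $C_2(t\delta+t^{-1})\le\frac12$,
both for $\chi$ and for $\chi'$. These choices do not depend on $P$. The set $U$,
which is specified below, will be contained in $M_\delta$.

\medskip\noindent\emph{The inequalities.}
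By (\ref{e:B}) we have $\|f\|\le2\|ED_Pf\|$ on $C_c^\infty(M_\delta,\chi)$. Assume
that $\tilde Q/\tilde P$ is bounded and that $D_Q$ commutes with $D_P$. Then by
(\ref{e:A}) and (\ref{e:mu}),
$$\|D_Qf\|\le2\|ED_PD_Qf\|=2\|ED_QD_Pf\|
\le2C_2t^m\big(\sup\tilde Q/\tilde P\big)\|D_Pf\| .$$
This is the sufficiency in (iii), and the case $Q=1$ is (i).

\medskip\noindent\emph{Solvability.}
The transpose $D^t$ of $D_P$ is a non-zero invariant operator of order at most $m$
on $C^\infty(M,\chi')$, so (i) holds for it on $M_\delta$. Let $f$ be a distribution
section. The $L_i$ span the tangent spaces, and $M_\delta$ is relatively compact. By
Sobolev's lemma there is an integer $l\ge0$ such that, for
$v\in C_c^\infty(M_\delta,\chi')$,
$$|\langle f,v\rangle|\le C\sum_{|I|\le l}\|L^Iv\|
\le C'\sum_{|I|\le l}\|L^ID^tv\| .$$
In the last step we used (i) and $D^tL^I=L^ID^t$. By the Hahn--Banach theorem there
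are square integrable sections $u_I$, vanishing outside $M_\delta$, with
$\langle f,v\rangle=\sum\langle u_I,L^ID^tv\rangle$. Then $u=\sum(L^I)^tu_I$
satisfies $D_Pu=f$ on $M_\delta$. If $f$ is locally square integrable we can take
$l=0$.

In particular there is $u_0$ with $D_Pu_0=\delta_o$ on $M_\delta$, where
$\langle\delta_o,v\rangle=v(1)$. Choose $\delta'<\delta/2$ and a compact neighborhood
$H_1$ of $1$ in $H$ so small that
$$U:=M_{\delta'}\subset gM_\delta\quad\text{for all }g\in\exp(B_{2\delta'})H_1 .$$
Let $dh$ be a left Haar measure on $H$, and let $\phi\in C_c^\infty(H)$ have support
in $H_1$ and satisfy $\int\phi\chi'\,dh=1$. Suppose $f$ is smooth. Without changing
it on $U$, we may assume that $f\in C_c^\infty(M_{2\delta'},\chi)$. In the coordinates
$g=e^Xh$ let
$$d\lambda(g)=f(e^X)J_M(X)\phi(h)\,dX\,dh.$$
This is a smooth measure of compact support on $G$, and
$\int v(g)\,d\lambda(g)=\langle f,v\rangle$ for $v\in C_c^\infty(M,\chi')$. In other
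words $\int g\delta_o\,d\lambda(g)=f$. The convolution $u=\int gu_0\,d\lambda(g)$ is
smooth, and $D_Pu=f$ on $U$. This proves (ii).

\medskip\noindent\emph{Necessity in {\rm (iii)}.}
Fix $\omega\in C_c^\infty(B_{\delta'})$ with $\hat\omega\ge0$ and $\hat\omega(0)>0$,
and fix $\phi\in C_c^\infty(H)$ with $\phi\ge0$ and $\phi\ge1$ on $H_1$. Given
$\xi\in\fq^*$, define $f\in C_c^\infty(U,\chi)$ by
$$f(e^X)=F(X)=\omega(X)\int_H\phi(h)e^{i(h\xi)(X)}dh .$$
Then $\hat F(\eta)=\int\phi(h)\hat\omega(\eta-h\xi)\,dh$, so $f\ne0$. For $Q\in\cI_m$
put $Q^\flat=\sum_{\alpha\ne0}|Q^{(\alpha)}|$. We claim that
\begin{equation}\label{e:quasi}
\|D_Qf-Q(\xi)f\|\le C\,Q^\flat(\xi)\,\|f\|,
\end{equation}
with $C$ independent of $\xi$.

Each $V^I(c_{\alpha,I}F)$ is a finite sum of functions of the same form as $F$. In
these, $\omega$ is replaced by other test functions, and $\phi$ by its derivatives,
all independent of $\xi$. For $h\in H_2:=\supp\phi$, the coefficients of the
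polynomial
$$\zeta\mapsto Q(h\xi+\zeta)-Q(\xi)=Q(\xi+h^{-1}\zeta)-Q(\xi)$$
are bounded by $CQ^\flat(\xi)$. Put $\psi(\eta)=(1+|\eta|)^{-n-1}$ and
$$\Psi_i(\eta)=\int_{H_i}\psi(\eta-h\xi)\,dh,\qquad i=1,2.$$
It follows from (\ref{e:normal}) and Plancherel's formula on $\fq$ that the left side
of (\ref{e:quasi}) is at most $CQ^\flat(\xi)\|\Psi_2\|_{L^2}$. Covering $H_2$ by
finitely many sets $h_jH_1$, we get $\Psi_2(\eta)\le C\sum_j\Psi_1(h_j^{-1}\eta)$.
Moreover $\psi\le C\,\psi*\hat\omega$, whence $\Psi_1\le C\,\psi*\hat F$. As $\psi$ is
integrable, $\|\Psi_2\|_{L^2}\le C\|f\|$, and (\ref{e:quasi}) is proved.

Assume now that $\|D_Qf\|\le C'\|D_Pf\|$ on $C_c^\infty(U,\chi)$. Applying
(\ref{e:quasi}) to $Q$ and to $P$, we obtain
$$|Q|\le C(\tilde P+Q^\flat)\quad\text{on }\fq^*.$$
For $\tau\ge1$ let $Q^*_\tau(\xi)=\sup_{|\zeta|\le\tau}|Q(\xi+\zeta)|$. Since all norms
on $\cP$ are equivalent, we have $\tilde Q\le CQ^*_\tau$, and for $|\zeta|\le\tau$
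$$Q^\flat(\xi+\zeta)\le C\tau^{-1}Q^*_\tau(\xi),\qquad
\tilde P(\xi+\zeta)\le C\tau^m\tilde P(\xi).$$
Thus $Q^*_\tau\le C\tau^m\tilde P+C\tau^{-1}Q^*_\tau$, with $C$ independent of $\tau$.
Taking $\tau$ large we conclude that $\tilde Q/\tilde P$ is bounded.\qed

\section{The sphere $S^3$}\label{s:sphere}

Regard first $S^3$ as the symmetric space ${\rm SO}(4)/{\rm SO}(3)$. The invariant
operators are the polynomials in the Laplacian $\Delta$. For $l=0,1,2,\dots$ the
operator $\Delta+l(l+2)$ annihilates the spherical harmonics of degree $l$, and its
image is orthogonal to them. Hence neither (i) nor (ii) of Theorem \ref{t:main} holds
with $U=M$.

Regard next $S^3\subset\C^2$ as ${\rm U}(2)/{\rm U}(1)$. This is a Gelfand pair, so the
invariant operators still commute, but it is not a symmetric pair. The tangential
vector field
$$\mathcal L=\bar z_2\,\partial_{z_1}-\bar z_1\,\partial_{z_2}$$
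is invariant under ${\rm SU}(2)$, and the center of ${\rm U}(2)$ multiplies it by a
unitary character. Therefore $\mathcal L\bar{\mathcal L}$ is ${\rm U}(2)$-invariant.
The commutator
$$[\mathcal L,\bar{\mathcal L}]=\sum_{j=1}^2
\big(z_j\,\partial_{z_j}-\bar z_j\,\partial_{\bar z_j}\big)$$
is everywhere linearly independent of $\mathcal L$ and $\bar{\mathcal L}$. By
H\"ormander's theorem \cite{Ho2}, a vector field with this property is nowhere locally
solvable; this is a form of Lewy's example. The same then holds for
$\mathcal L\bar{\mathcal L}$. Thus Theorem \ref{t:main} does not extend from symmetric
spaces to homogeneous spaces with a commutative algebra of invariant operators.

\begin{thebibliography}{99}
\small
\bibitem{An} N. B. Andersen, Invariant fundamental solutions and solvability for
${\rm GL}(n,\C)/{\rm U}(p,q)$, Math. Scand. 86 (2000), 143--160.
\bibitem{ADS} M. Andler, A. Dvorsky and S. Sahi, Kontsevich quantization and invariant
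distributions on Lie groups, Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 371--390.
\bibitem{BS1} E. P. van den Ban and H. Schlichtkrull, Convexity for invariant
differential operators on semisimple symmetric spaces, Compositio Math. 89 (1993),
301--313.
\bibitem{BS2} E. P. van den Ban and H. Schlichtkrull, The most continuous part of the
Plancherel decomposition for a reductive symmetric space, Ann. of Math. 145 (1997),
267--364.
\bibitem{CT} A. S. Cattaneo and C. Torossian, Quantification pour les paires
sym\'etriques et diagrammes de Kontsevich, Ann. Sci. \'Ecole Norm. Sup. 41 (2008),
789--854.
\bibitem{Ch} W. Chang, Global solvability of the Laplacians on pseudo-Riemannian
symmetric spaces, J. Funct. Anal. 34 (1979), 481--492.
\bibitem{Da} R. Daher, R\'esolubilit\'e sur un espace riemannien sym\'etrique, Bull. Soc.
Math. France 127 (1999), 349--362.
\bibitem{Du1} M. Duflo, Op\'erateurs diff\'erentiels bi-invariants sur un groupe de Lie,
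Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 265--288.
\bibitem{Du2} M. Duflo, Op\'erateurs diff\'erentiels invariants sur un espace
sym\'etrique, C. R. Acad. Sci. Paris S\'er. A 289 (1979), 135--137.
\bibitem{DR} M. Duflo and M. Ra\"{\i}s, Sur l'analyse harmonique sur les groupes de Lie
r\'esolubles, Ann. Sci. \'Ecole Norm. Sup. 9 (1976), 107--144.
\bibitem{He1} S. Helgason, Fundamental solutions of invariant differential operators on
symmetric spaces, Amer. J. Math. 86 (1964), 565--601.
\bibitem{He2} S. Helgason, The surjectivity of invariant differential operators on
symmetric spaces I, Ann. of Math. 98 (1973), 451--479.
\bibitem{He3} S. Helgason, Invariant differential equations on homogeneous manifolds,
Bull. Amer. Math. Soc. 83 (1977), 751--774.
\bibitem{Ho1} L. H\"ormander, On the theory of general partial differential operators,
Acta Math. 94 (1955), 161--248.
\bibitem{Ho2} L. H\"ormander, Differential equations without solutions, Math. Ann. 140
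(1960), 169--173.
\bibitem{Ho3} L. H\"ormander, \emph{The Analysis of Linear Partial Differential
Operators I, II}, Springer, 1983.
\bibitem{How} R. Howe, A symbolic calculus for nilpotent groups, in \emph{Operator
Algebras and Group Representations I}, Pitman, 1984, 254--277.
\bibitem{KV} M. Kashiwara and M. Vergne, The Campbell--Hausdorff formula and invariant
hyperfunctions, Invent. Math. 47 (1978), 249--272.
\bibitem{Li} A. Lichnerowicz, Op\'erateurs diff\'erentiels invariants sur un espace
homog\`ene, Ann. Sci. \'Ecole Norm. Sup. 81 (1964), 341--385.
\bibitem{OS1} G. \'Olafsson and H. Schlichtkrull, A local Paley--Wiener theorem for
compact symmetric spaces, Adv. Math. 218 (2008), 202--215.
\bibitem{OS2} G. \'Olafsson and H. Schlichtkrull, Fourier transforms of spherical
distributions on compact symmetric spaces, arXiv:0810.0062.
\bibitem{Ra} M. Ra\"{\i}s, Solutions \'el\'ementaires des op\'erateurs diff\'erentiels
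bi-invariants sur un groupe de Lie nilpotent, C. R. Acad. Sci. Paris S\'er. A 273
(1971), 495--498.
\bibitem{Ro0} F. Rouvi\`ere, Sur la r\'esolubilit\'e locale des op\'erateurs
bi-invariants, Ann. Scuola Norm. Sup. Pisa (4) 3 (1976), 231--244.
\bibitem{Ro1} F. Rouvi\`ere, Espaces sym\'etriques et m\'ethode de Kashiwara--Vergne,
Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 553--581.
\bibitem{Ro2} F. Rouvi\`ere, \emph{Symmetric Spaces and the Kashiwara--Vergne Method},
Lecture Notes in Math. 2115, Springer, 2014.
\bibitem{To} C. Torossian, M\'ethodes de Kashiwara--Vergne--Rouvi\`ere pour certains
espaces sym\'etriques, arXiv:math/0202217.
\bibitem{Wi} H. Widom, A complete symbolic calculus for pseudodifferential operators,
Bull. Sci. Math. 104 (1980), 19--63.
\end{thebibliography}
\end{document}
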